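\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\ZZ{{\mathbb Z}}
\def\M{{\mathcal M}}
\def\P{{\mathcal P}}
\newcommand{\full}[1]{[\![#1]\!]}

\begin{document}

\title{Toeplitz subshifts with amenable topological full groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every countably infinite, amenable and residually finite group $G$ acts freely on a Toeplitz subshift whose topological full group is amenable. The underlying odometer can be chosen at will, and no condition is imposed on the growth of $G$. If a finite index subgroup of $G$ maps onto $\ZZ$, then the sets of invariant probability measures of such subshifts realize all metrizable Choquet simplices.
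\end{abstract}

\maketitle

\section{Introduction}

The {\it topological full group} of an action of a group $G$ on the Cantor set consists of the homeomorphisms which coincide locally with elements of $G$ \cite{GPS}. For minimal subshifts these groups are a source of finitely generated simple groups \cite{Ma,Ne}. Juschenko and Monod \cite{JM} proved that the topological full group of a minimal $\ZZ$-action is amenable, and obtained in this way the first infinite finitely generated simple amenable groups (a finitely presented one was announced recently in \cite{OA}). Elek and Monod \cite{EM} showed that this theorem fails for $\ZZ^2$, and Sz\H{o}ke \cite{Sz} that it fails for every finitely generated group which is not virtually cyclic.

These results leave open the problem of existence: which amenable groups act freely on {\it some} minimal subshift with an amenable topological full group? Odometers of amenable groups have amenable topological full groups \cite{CM}, but they are not subshifts, and their topological full groups contain no infinite finitely generated simple group. For $\ZZ^2$ there are examples coming from interval exchanges, due to Juschenko, Matte Bon, Monod and de la Salle \cite{JMMS}. The proofs in \cite{JM,JMMS}, like the general criterion of \cite{JNS}, rest on the recurrence of the random walk on an orbit. For a free action of an infinite finitely generated group, recurrence holds only if the group is virtually $\ZZ$ or $\ZZ^2$. We know of no earlier example in which the acting group is finitely generated and not virtually abelian. Our main result solves the problem for all residually finite groups.

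\begin{mainA}
Let $G$ be a countably infinite, amenable and residually finite group, and let $O$ be a $G$-odometer. Then $O$ has an almost 1-1 extension which is a uniquely ergodic Toeplitz subshift of $\{0,1\}^G$ with amenable topological full group. The action of $G$ on this subshift is free.
\end{mainA}

The theorem applies, for instance, to $\ZZ^d$ for every $d\geq1$, to the infinite polycyclic groups, to the lamplighter groups $(\ZZ/2\ZZ)\wr\ZZ^d$ and to the Grigorchuk group. Both amenability and residual finiteness are necessary for the existence of a free Toeplitz subshift with amenable topological full group (Remark \ref{necessary}).

We do not use random walks. We split one orbit of the odometer into two, by means of a function with a single discontinuity. The resulting system is a limit of non-minimal systems, each made of a copy of the odometer and one discrete orbit, whose topological full groups are amenable for elementary reasons. A F\o lner set is described by finitely many relations, so it survives in every sufficiently close system. It is then enough to choose each scale of the construction after the F\o lner set of the previous one.

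The persistence of F\o lner sets under small perturbations of a marked group is a standard fact, and the approximation of topological full groups by simpler groups goes back to Grigorchuk and Medynets \cite{GM}. The subshifts of Theorem A are versions of the period doubling subshift; similar ones are used for another purpose in \cite{ST}. On the algebraic side, the closest result is that of Kionke and Schesler \cite{KS}, who embed every finitely generated, residually finite, amenable group in a finitely generated simple amenable group.

The same splitting can be performed on any free minimal system with amenable topological full group. Together with the theorem of Juschenko and Monod, it allows us to prescribe the invariant measures.

\begin{mainB}
Let $G$ be a countable, amenable and residually finite group having a finite index subgroup which maps onto $\ZZ$, and let $K$ be a metrizable Choquet simplex. Then there is a free Toeplitz $G$-subshift with amenable topological full group, whose simplex of invariant probability measures is affinely homeomorphic to $K$.
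\end{mainB}

An infinite finitely generated virtually solvable group always has such a subgroup. Thus Theorem B covers all infinite finitely generated amenable linear groups.

Section 2 fixes the notation and states the results that we quote. In Section 3 we show that F\o lner sets pass to nearby systems, and in Section 4 we split an orbit. Section 5 provides the systems to which the splitting is applied. The two theorems are proved in Section 6, which ends with a consequence for simple groups.

\section{Definitions and known results}

Throughout the paper $G$ is a countably infinite group with unit $e$. A {\it $G$-system} is a nonempty, compact, metrizable and zero-dimensional space $Y$ with a continuous left action of $G$. A {\it subsystem} is a nonempty closed invariant subset. The system is {\it minimal} if it has no proper subsystem, and {\it free} if every point has trivial stabilizer. A free minimal system is a Cantor set. We write $\M(Y)$ for the set of invariant probability measures of $Y$.

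A {\it factor map} is a continuous equivariant surjection. A factor map $Y\to Z$ between minimal systems is {\it almost 1-1} if some point of $Z$ has exactly one preimage. In this case the points with one preimage form a dense $G_\delta$ subset of $Z$.

\subsection{Toeplitz subshifts and odometers.}
For a finite alphabet $A$, the group $G$ acts on $A^G$ by $(gx)(h)=x(hg)$. A {\it subshift} is a subsystem of $A^G$. A point $x\in A^G$ is {\it Toeplitz} if for every $h\in G$ there is a finite index subgroup $\Gamma$ such that $x(h\gamma)=x(h)$ for all $\gamma\in\Gamma$. Its orbit closure is then minimal, and is called a {\it Toeplitz subshift} (see \cite{CP1,Kr}).

Let $(\Gamma_n)_{n\geq0}$ be a decreasing sequence of finite index normal subgroups of $G$ with trivial intersection. Such a sequence exists exactly when $G$ is residually finite. The associated {\it odometer} is the compact group $O=\varprojlim G/\Gamma_n$, on which its dense subgroup $G$ acts by left multiplication. This system is free and minimal, and the Haar measure is its only invariant probability measure. A bar denotes closure in $O$. The subgroups $\overline{\Gamma}_n$ are normal and clopen, they form a base of neighborhoods of $e$, and $O/\overline{\Gamma}_n=G/\Gamma_n$.

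A minimal subshift with an almost 1-1 factor map $\pi$ onto $O$ is a Toeplitz subshift \cite{CP1}. Indeed, suppose that $\pi^{-1}(o)=\{x\}$. By compactness, each neighborhood of $x$ contains $\pi^{-1}(\overline{\Gamma}_no)$ for some $n$, and hence contains $\Gamma_nx$. So $x$ is Toeplitz.

We need the following realization theorem for $\ZZ$. It goes back to Downarowicz \cite{Do}, and in this form it is the case $G=\ZZ$ of \cite[Theorem A]{CP2}.

\begin{theorem}\label{realization}
Let $K$ be a metrizable Choquet simplex. Every $\ZZ$-odometer has an almost 1-1 extension which is a Toeplitz $\ZZ$-subshift $Y$ with $\M(Y)$ affinely homeomorphic to $K$.
\end{theorem}

\subsection{Amenable groups.}
A group $\Lambda$ is {\it amenable} if for every finite $S\subseteq\Lambda$ and every $\varepsilon>0$ there is a nonempty finite set $E\subseteq\Lambda$ with $|sE\triangle E|<\varepsilon|E|$ for all $s\in S$. An equivalent condition, due to Reiter, is that for all such $S$ and $\varepsilon$ there is a probability measure $m$ on $\Lambda$ with $\|sm-m\|_1<\varepsilon$ for all $s\in S$. Finite groups are amenable, and amenability is preserved by subgroups, extensions and directed unions.

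\subsection{Topological full groups.}
Let $Y$ be a free $G$-system. We denote by $\P(Y)$ the set of maps $\varphi:Y\to Y$ of the form
$$
\varphi(y)=c_\varphi(y)\,y,\qquad c_\varphi:Y\to G\ \mbox{ locally constant}.
$$
It is a countable monoid under composition. Its group of invertible elements is the {\it topological full group} $\full{Y}$. We shall use two remarks repeatedly.
\begin{itemize}
\item[(P1)] By freeness, $\varphi(y)=\psi(y)$ if and only if $c_\varphi(y)=c_\psi(y)$. Hence two elements of $\P(Y)$ agree on a clopen set.
\item[(P2)] The elements of $\P(Y)$ send every subsystem $Y'$ into itself. The restriction map $\P(Y)\to\P(Y')$ is onto, since a locally constant function on $Y'$ extends to a locally constant function on $Y$.
\end{itemize}
We say that $\varphi\in\P(Y)$ is {\it invertible on} $Y'$ if its restriction belongs to $\full{Y'}$.

\begin{theorem}[\cite{JM}]\label{JMtheorem}
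The topological full group of a minimal homeomorphism of the Cantor set is amenable.
\end{theorem}

\section{F\o lner sets of nearby systems.}

In general an element of the topological full group of a subsystem does not extend to an invertible element of the ambient system. For this reason we compare subsystems by means of the monoid $\P$.

\begin{lemma}\label{stability}
Let $\Omega$ be a free $G$-system, let $Y$ be a subsystem, and let $S\subseteq\P(\Omega)$ be a finite set of maps which are invertible on $Y$.
\begin{enumerate}
\item There is a clopen set $V\supseteq Y$ such that the elements of $S$ are invertible on every subsystem contained in $V$.
\item Suppose that $\full{Y}$ is amenable, and let $\varepsilon>0$. Then $V$ can be chosen so that, for every subsystem $Y'\subseteq V$, there is a probability measure $m$ on $\full{Y'}$ with
$$
\|(\varphi|_{Y'})\,m-m\|_1<\varepsilon\quad\mbox{for every }\varphi\in S.
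$$
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf 1.} For $\varphi\in S$, extend the inverse of $\varphi|_Y$ to an element $\varphi'$ of $\P(\Omega)$. By (P1), the set
$$
V=\{y\in\Omega:\ \varphi\varphi'(y)=\varphi'\varphi(y)=y\mbox{ for all }\varphi\in S\}
$$
is clopen. It contains $Y$ and has the required property.

\medskip

{\bf 2.} Choose a nonempty finite set $E\subseteq\full{Y}$ such that $|(\varphi|_Y)E\triangle E|<\varepsilon|E|$ for every $\varphi\in S$. Extend each $a\in E$ to an element $\tilde a$ of $\P(\Omega)$. Apply (1) to $S\cup\{\tilde a:a\in E\}$, and let $V$ be the intersection of the resulting set with the finitely many clopen sets
$$
\{y\in\Omega:\ \varphi\tilde a(y)=\tilde b(y)\},\quad\mbox{where }\varphi\in S,\ a,b\in E\mbox{ and }(\varphi|_Y)\,a=b.
$$
Then $V$ contains $Y$.

Let $Y'\subseteq V$ be a subsystem, and put $m=|E|^{-1}\sum_{a\in E}\delta_{\tilde a|_{Y'}}$. For $\varphi\in S$ we have
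$$
|E|\,\big((\varphi|_{Y'})\,m-m\big)=\sum_{a\in E}\delta_{(\varphi\tilde a)|_{Y'}}-\sum_{b\in E}\delta_{\tilde b|_{Y'}}.
$$
Whenever $(\varphi|_Y)\,a=b$, the term $a$ of the first sum cancels the term $b$ of the second one. The number of remaining terms is $|(\varphi|_Y)E\triangle E|$, which gives the inequality.
\end{proof}

The systems to which we apply Lemma \ref{stability} are of the following kind.

\begin{lemma}\label{discrete}
Let $Y$ be a free $G$-system and let $B$ be a subsystem, each of whose neighborhoods contains all but finitely many points of $Y$. If $\full{B}$ is amenable, then so is $\full{Y}$.
\end{lemma}

\begin{proof}
Consider the restriction homomorphism $\full{Y}\to\full{B}$. Its image is amenable. By (P1), an element of its kernel is the identity on a neighborhood of $B$, so it moves only finitely many points. Hence the kernel is locally finite, and $\full{Y}$ is amenable.
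\end{proof}

\section{Splitting an orbit.}

In this section $Z$ is a free minimal $G$-system with a compatible metric $d$, and $\xi$ is a point of $Z$. We work in the free $G$-system
$$
\Omega=Z\times\{0,1\}^G,
$$
endowed with the diagonal action.

\subsection{Construction of the extension.}
Let
$$
Z=U_0\supsetneq U_1\supsetneq U_2\supsetneq\cdots
$$
be clopen sets with $\bigcap_{k}U_k=\{\xi\}$. They will be specified in Proposition \ref{amenable}. Define $f:Z\setminus\{\xi\}\to\{0,1\}$ by
$$
f(z)\equiv k \pmod 2\quad\mbox{for } z\in U_k\setminus U_{k+1}.
$$
This function is locally constant, and it takes both values in every neighborhood of $\xi$. We set
$$
X=\{(z,x)\in\Omega:\ x(h)=f(hz)\mbox{ for every }h\in G\mbox{ such that }hz\neq\xi\},
$$
and we call $\pi:X\to Z$ the first projection.

\begin{lemma}\label{extension}
The set $X$ is a minimal subsystem of $\Omega$. The factor map $\pi$ is one-to-one over $Z\setminus G\xi$ and two-to-one over $G\xi$. It induces an affine homeomorphism from $\M(X)$ onto $\M(Z)$.
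\end{lemma}

\begin{proof}
For each $h$, the condition ``$hz=\xi$ or $x(h)=f(hz)$'' is closed. So $X$ is closed, and it is clearly invariant. The statement about the fibers follows from freeness.

A subsystem of $X$ projects onto $Z$, so it contains $\pi^{-1}(Z\setminus G\xi)$. To prove minimality, it is therefore enough to show that every point $(\xi,x)\in X$ lies in the closure of this invariant set. The sets $U_k\setminus U_{k+1}$ are nonempty clopen subsets of a Cantor set, so we can choose $z_k\in U_k\setminus U_{k+1}$ outside $G\xi$. Then $z_k\to\xi$, and $f(hz_k)\to f(h\xi)$ for every $h\neq e$. Along the integers $k\equiv x(e)\pmod 2$, the points of $X$ over $z_k$ converge to $(\xi,x)$.

The orbit $G\xi$ is infinite, so it is null for every measure in $\M(Z)$. On its complement $\pi$ has an equivariant Borel inverse. Hence the continuous affine map $\M(X)\to\M(Z)$ is a bijection, and by compactness a homeomorphism.
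\end{proof}

The next lemma gives a condition under which $X$ is symbolic.

\begin{lemma}\label{symbolic}
Let $p:Z\to Z_0$ be a factor map. Suppose that the fibers of $p$ are the orbits of a group $L$ of homeomorphisms of $Z$ commuting with $G$. Then the map $(z,x)\mapsto(p(z),x)$ is injective on $X$. In particular, if $Z_0$ is a subshift, then $X$ is conjugate to a subshift.
\end{lemma}

\begin{proof}
Suppose that $(z,x)$ and $(t(z),x)$ belong to $X$, with $t\in L$. Then $f(u)=f(t(u))$ for all but at most two points $u$ of the orbit $Gz$. These points are dense in $Z$, so by continuity
$$
f=f\circ t\quad\mbox{on }Z\setminus\{\xi,t^{-1}(\xi)\}.
$$
If $t(\xi)\neq\xi$, then $f\circ t$ is constant near $\xi$, whereas $f$ is not. Hence $t(\xi)=\xi$. Since $t$ commutes with a minimal action, it is the identity.
\end{proof}

\subsection{Approximation by non-minimal systems.}
For $k\geq0$, let $f_k:Z\to\{0,1\}$ be the continuous function which equals $f$ outside $U_k$ and is congruent to $k$ modulo $2$ on $U_k$. Notice that $f_k=f$ outside $U_{k+1}$. The subsystem
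$$
B_k=\{(z,x)\in\Omega:\ x(h)=f_k(hz)\mbox{ for every }h\in G\}
$$
is conjugate to $Z$. Let $y_k\in\Omega$ be obtained from the point of $B_k$ over $\xi$ by changing the symbol at $e$, and put
$$
Y_k=B_k\cup Gy_k.
$$
The point $gy_k$ differs from the point of $B_k$ over $g\xi$ only by its symbol at $g^{-1}$. Consequently every neighborhood of $B_k$ contains all but finitely many points of $Y_k$. In particular $Y_k$ is compact, so it is a subsystem of $\Omega$. It depends only on $\xi$ and on $U_0,\dots,U_k$.

\begin{lemma}\label{close}
The systems $Y_k$ approximate $X$ in the following two senses.
\begin{enumerate}
\item Given $U_0,\dots,U_k$ and a neighborhood $V$ of $Y_k$, there is a neighborhood $U$ of $\xi$ such that $X\subseteq V$ for every choice of $U_{k+1},U_{k+2},\dots$ with $U_{k+1}\subseteq U$.
\item Given the whole sequence $(U_k)_{k\geq0}$, every neighborhood of $X$ contains $Y_k$ for all sufficiently large $k$.
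\end{enumerate}
\end{lemma}

\begin{proof}
{\bf 1.} By compactness there are $\delta>0$ and a finite set $F\subseteq G$ such that $(z,x)\in V$ as soon as some $(z',x')\in Y_k$ satisfies $d(z,z')<\delta$ and $x|_F=x'|_F$. Since the action is free and $f_k$ is continuous, $\xi$ has a neighborhood $U$ such that
\begin{itemize}
\item[(i)] the sets $h^{-1}U$, $h\in F$, are pairwise disjoint and have diameter less than $\delta$;
\item[(ii)] $f_k$ is constant on $h'h^{-1}U$ for all $h,h'\in F$.
\end{itemize}

Suppose that $U_{k+1}\subseteq U$, and let $(z,x)\in X$. If $x(h)=f_k(hz)$ for every $h\in F$, then comparison with the point of $B_k$ over $z$ shows that $(z,x)\in V$.

Otherwise, take $h\in F$ with $x(h)\neq f_k(hz)$. This forces $hz\in U_{k+1}\subseteq U$, so by (i) there is only one such $h$. Write $h^{-1}y_k=(h^{-1}\xi,x')$. Both $hz$ and $\xi$ lie in $U$, so (i) gives $d(z,h^{-1}\xi)<\delta$, and (ii) gives
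$$
f_k(h'z)=f_k(h'h^{-1}\xi)\quad\mbox{for every }h'\in F.
$$
The patterns $x|_F$ and $x'|_F$ are both obtained from this common pattern by changing the symbol at $h$. Hence they are equal, and $(z,x)\in V$.

\medskip

{\bf 2.} By compactness, it is enough to show that if $k_j\to\infty$ and $(z_j,x_j)\in Y_{k_j}$ converges to $(z,x)$, then $(z,x)\in X$. Let $h\in G$ satisfy $hz\neq\xi$. For large $j$ we have $hz_j\notin U_{k_j}$, and therefore $x_j(h)=f_{k_j}(hz_j)=f(hz_j)$. Passing to the limit we get $x(h)=f(hz)$.
\end{proof}

\subsection{Choice of the scales.}

\begin{proposition}\label{amenable}
If $\full{Z}$ is amenable, then the sequence $(U_k)_{k\geq0}$ can be chosen so that $\full{X}$ is amenable.
\end{proposition}

\begin{proof}
Enumerate $\P(\Omega)=\{\varphi_0,\varphi_1,\dots\}$. This enumeration does not depend on the sets to be chosen. We start with $U_0=Z$.

Suppose that $U_0,\dots,U_k$ are defined. They determine $Y_k$, and $\full{Y_k}$ is amenable by Lemma \ref{discrete}. Put
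$$
S_k=\{\varphi_i:\ i\leq k\mbox{ and }\varphi_i\mbox{ is invertible on }Y_k\}.
$$
Let $V_k$ be the neighborhood of $Y_k$ given by Lemma \ref{stability}(2) for $S_k$ and $\varepsilon=1/(k+1)$. Let $U$ be the neighborhood of $\xi$ given by Lemma \ref{close}(1) for $V_k$. We take for $U_{k+1}$ a clopen neighborhood of $\xi$ of diameter at most $1/(k+1)$, contained in $U$ and strictly contained in $U_k$.

This defines a sequence with intersection $\{\xi\}$, and the corresponding system satisfies $X\subseteq V_k$ for every $k$.

Let $S\subseteq\full{X}$ be finite. By (P2), there is a finite set $\tilde S\subseteq\P(\Omega)$ whose restrictions to $X$ are the elements of $S$. By Lemma \ref{stability}(1) applied to $X$, and by Lemma \ref{close}(2), the elements of $\tilde S$ are invertible on $Y_k$ for all large $k$. Hence $\tilde S\subseteq S_k$ for all large $k$. Since $X\subseteq V_k$, for each such $k$ there is a probability measure $m$ on $\full{X}$ with $\|sm-m\|_1<1/(k+1)$ for every $s\in S$. This is Reiter's condition.
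\end{proof}

\section{Extensions of odometers with amenable topological full groups.}

In this section $G$ is amenable and $O$ is the odometer associated to $(\Gamma_n)_{n\geq0}$. When $Z_0$ is a single point, the next lemma says that $\full{O}$ is amenable, which is a result of Cortez and Medynets \cite{CM}.

\begin{lemma}\label{base}
Let $Z_0$ be a $G$-system and let $Z$ be a subsystem of $Z_0\times O$. For $n\geq0$ put
$$
C_n=\{\zeta\in Z_0:\ (\zeta,o)\in Z\mbox{ for some }o\in\overline{\Gamma}_n\}.
$$
Suppose that for every $n$, either $C_n$ is a single point, or $C_n$ is a Cantor set on which the elements of $\Gamma_n$ act as powers of one minimal homeomorphism $T_n$. Then $\full{Z}$ is amenable.
\end{lemma}

\begin{proof}
The system $Z$ is free because $O$ is. Let $q_n:Z\to Z_0\times G/\Gamma_n$ be the natural equivariant map. Let $\Lambda_n$ be the set of $\varphi\in\full{Z}$ such that $c_\varphi$ and $c_{\varphi^{-1}}$ factor through $q_n$. Since $q_n$ is equivariant, every $\varphi\in\Lambda_n$ induces a homeomorphism $\theta(\varphi)$ of $q_n(Z)$. The identity
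\begin{equation}\label{cocycle}
c_{\varphi\psi}=(c_\varphi\circ\psi)\,c_\psi
\end{equation}
then shows that $\Lambda_n$ is a subgroup, and $\theta$ is a homomorphism. A locally constant function on $Z$ factors through $q_n$ for all large $n$, so $\full{Z}$ is the increasing union of the groups $\Lambda_n$. It remains to prove that the kernel and the image of $\theta$ are amenable.

If $\varphi,\psi\in\ker\theta$, then $c_\varphi\circ\psi=c_\varphi$. By (\ref{cocycle}), the map $\varphi\mapsto c_\varphi$ embeds $\ker\theta$ in the group of locally constant functions $Z\to G$ with the pointwise product. This group is a directed union of finite powers of $G$, so it is amenable.

If $C_n$ is a point, then $q_n(Z)$ is finite, and so is the image of $\theta$. In the other case, let $g_1,\dots,g_r$ be representatives of the cosets of $\Gamma_n$. We identify $C_n\times\{1,\dots,r\}$ with $q_n(Z)$ by $(\zeta,i)\mapsto(g_i\zeta,g_i\Gamma_n)$. An element $c\in G$ with $cg_i=g_j\gamma$, $\gamma\in\Gamma_n$, sends $(\zeta,i)$ to $(\gamma\zeta,j)$. Thus $\theta(\varphi)$ has the form
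$$
(\zeta,i)\longmapsto(T_n^{\,l}\zeta,j),
$$
where $l$ and $j$ are locally constant functions of $(\zeta,i)$. Define $R(\zeta,i)=(\zeta,i+1)$ for $i<r$, and $R(\zeta,r)=(T_n\zeta,1)$. Then $R$ is a minimal homeomorphism of a Cantor set, and $(T_n^{\,l}\zeta,j)=R^{\,lr+j-i}(\zeta,i)$. So the image of $\theta$ is contained in the topological full group of $R$, which is amenable by Theorem \ref{JMtheorem}.
\end{proof}

\section{Proofs of Theorems A and B.}

\subsection{Residually finite groups.}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{base}, the group $\full{O}$ is amenable. Proposition \ref{amenable} with $Z=O$ gives a free system $X$ such that $\full{X}$ is amenable. By Lemma \ref{extension}, $X$ is a minimal and uniquely ergodic almost 1-1 extension of $O$.

The right translations of $O$ commute with $G$ and act transitively. So Lemma \ref{symbolic} applies with $Z_0$ a single point, and the second projection conjugates $X$ to a subshift of $\{0,1\}^G$. This subshift is Toeplitz, because it is a minimal almost 1-1 extension of an odometer.
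\end{proof}

\begin{remark}\label{necessary}
Suppose that $G$ acts freely on a Toeplitz subshift $X$ and that $\full{X}$ is amenable. Then $G$ is amenable, since it embeds in $\full{X}$. Let $x\in X$ be a Toeplitz point and let $g\neq e$. There is $h$ with $x(hg)\neq x(h)$, so $g$ lies outside the finite index subgroup associated to $h$. Hence $G$ is residually finite.
\end{remark}

\subsection{Prescribed invariant measures.}

\begin{proof}[Proof of Theorem B]
Let $H$ be a finite index subgroup of $G$ and let $\chi:H\to\ZZ$ be a surjective homomorphism, with kernel $N$. Choose a decreasing sequence $(\Gamma_n)_{n\geq0}$ of finite index normal subgroups of $G$, with trivial intersection, such that $\Gamma_n\subseteq\chi^{-1}(2^n\ZZ)$. Let $O$ be the associated odometer.

Write $\chi(\Gamma_n)=p_n\ZZ$, where $p_n\geq2^n$, and let $O'=\varprojlim\ZZ/p_n\ZZ$. The homomorphism $\chi$ extends to a continuous surjective homomorphism $\bar\chi:\overline H\to O'$. The kernel of $H/\Gamma_n\to\ZZ/p_n\ZZ$ is $N\Gamma_n/\Gamma_n$, so the kernel of $\bar\chi$ is $\overline N$.

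By Theorem \ref{realization}, there are a Toeplitz subshift $Y\subseteq A^\ZZ$, with shift $T$, and an almost 1-1 factor map $\tau:Y\to O'$, such that $\M(Y)$ is affinely homeomorphic to $K$. Take a new symbol $*$. We identify $\zeta\in Y$ with the point of $(A\cup\{*\})^G$ which equals $\zeta\circ\chi$ on $H$ and $*$ outside $H$. Then $h\in H$ acts on $Y$ as $T^{\chi(h)}$. The sets $gY$, for $gH\in G/H$, are pairwise disjoint, and their union $Z_0$ is a $G$-subshift. We define
$$
M=\{(\zeta,o)\in Y\times\overline H:\ \tau(\zeta)=\bar\chi(o)\}
\quad\mbox{and}\quad
Z=\bigsqcup_{gH\in G/H}gM\ \subseteq\ Z_0\times O.
$$
The set $M$ is closed and $H$-invariant, and $Z$ is a free $G$-system.

\medskip

{\it Step 1: $Z$ is minimal and $\M(Z)$ is affinely homeomorphic to $K$.}
The compact group $\overline N$ acts on $M$ by left multiplication on the second coordinate. This action extends that of $N$, and it is transitive on each fiber of the projection $M\to Y$. Hence a nonempty closed $H$-invariant subset of $M$ is a union of fibers. It projects onto $Y$, so it is equal to $M$. It follows that $Z$ is minimal.

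An $H$-invariant probability measure on $M$ is $\overline N$-invariant. It is therefore obtained from its projection to $Y$ by putting the Haar measure on each fiber. Conversely, $H$ permutes the fibers and their Haar measures, so this lift of a measure in $\M(Y)$ is $H$-invariant. Finally, the normalized restriction to the clopen set $M$ identifies $\M(Z)$ with the set of $H$-invariant probability measures on $M$. We obtain a continuous affine bijection $\M(Z)\to\M(Y)$, which is a homeomorphism by compactness.

\medskip

{\it Step 2: $\full{Z}$ is amenable.}
The set $gM$ lies over $g\overline H$, and these cosets of $\overline H$ are pairwise disjoint. Since $\overline\Gamma_n\subseteq\overline H$, the set $C_n$ of Lemma \ref{base} is $\tau^{-1}(p_nO')$. This is a clopen subset of the Cantor set $Y$, and the first return map of $T$ to it is $T^{p_n}$. So $T^{p_n}$ is minimal on $C_n$. The elements of $\Gamma_n$ act on $C_n$ as powers of $T^{p_n}$, and Lemma \ref{base} applies.

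\medskip

{\it Step 3: Splitting an orbit of $Z$.}
Proposition \ref{amenable} gives an extension $X$ of $Z$ such that $\full{X}$ is amenable. It is free. By Lemma \ref{extension} and Step 1, it is minimal and $\M(X)$ is affinely homeomorphic to $K$.

The group $\overline N$ also acts on $Z$ by right multiplication on the second coordinate. This action commutes with $G$, and its orbits are the fibers of the projection $Z\to Z_0$. By Lemma \ref{symbolic}, $X$ is conjugate to a subshift.

Uncountably many points of $O'$ have a single preimage under $\tau$. If $o\in\overline H$ and $\bar\chi(o)$ is such a point, then $o$ has a single preimage in $Z$. The map $X\to Z$ is one-to-one outside a countable set, so some point of $O$ has a single preimage in $X$. Hence $X$ is an almost 1-1 extension of $O$, and the subshift is Toeplitz.
\end{proof}

\subsection{Simple groups.}
Let $X$ be a free minimal $G$-system. Whenever $U$ is clopen and $U$, $gU$, $hU$ are pairwise disjoint, there is an element of order three in $\full{X}$ which maps $x\mapsto gx\mapsto hx\mapsto x$ for $x\in U$ and fixes the other points. These elements generate the {\it alternating full group} of $X$. Nekrashevych \cite{Ne} proved that this group is simple, and that it is finitely generated when $G$ is finitely generated and $X$ is a subshift.

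\begin{corollary}
Let $G$ be an infinite, finitely generated, amenable and residually finite group. Then there is an infinite finitely generated simple amenable group acting minimally on the Cantor set, all of whose orbital graphs are bi-Lipschitz equivalent to the Cayley graph of $G$.
\end{corollary}

\begin{proof}
Take the alternating full group $\Lambda$ of the subshift $X$ of Theorem A. It is finitely generated, simple and amenable. Each of its generators coincides piecewise with finitely many elements of $G$. Conversely, by freeness, an element $g\neq e$ of $G$ coincides near any given point with one of the elements of order three described above. By compactness, each generator of $G$ coincides piecewise with finitely many elements of $\Lambda$. So $\Lambda$ and $G$ have the same orbits, and the two word metrics on each orbit are bi-Lipschitz equivalent. The conclusion follows since $G$ acts freely and minimally.
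\end{proof}

\begin{remark}
Our proof needs a free system with amenable topological full group to start from, and residual finiteness serves to provide one. We do not know whether every amenable group has such a system; the wreath product $S_3\wr\ZZ$ is a first case to examine. Nor do we know whether Theorem B holds for all the groups of Theorem A.
\end{remark}

\end{document}
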